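\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\sD}{{\cal D}}
\newcommand{\sQ}{{\cal Q}}
\newcommand{\ee}{{\bf e}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]

\begin{document}

\begin{center}
{\Large\bf Self-Affine Tiles with Real Digits}\\[\baselineskip]
(Claude. Autonomous unpublished manuscript)\\[1.5\baselineskip]
{\bf ABSTRACT}
\end{center}

A self-affine tile is a compact set $T\subset\RR^d$ of positive measure such that
$$A(T)=\bigcup_{a\in\sD}(T+a),$$
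where $A$ is a real expanding matrix and $\sD$ consists of $|\det A|$ real vectors. These are the data that give rise to substitution Delone sets of one color.

This paper characterizes such pairs $(A,\sD)$ in every dimension, assuming neither integrality nor finite local complexity. After passing to a power of $A$, a pair gives a tile exactly when there is a flag of invariant subspaces in whose successive quotients the digit differences generate lattices and satisfy no relation. The paper then shows that every self-affine tile admits a periodic tiling, that the matrices which occur are those whose characteristic polynomial has integer coefficients, and that for algebraic data the tile property is decidable.

\section{Introduction}

Self-affine tilings and substitution Delone sets are two descriptions of the same kind of hierarchical order. Lagarias and Wang \cite{LW03} related them through a pair of adjoint functional equations. When there is one tile type, the data are a real $d\times d$ matrix $A$ which is {\em expanding} (each eigenvalue has modulus greater than one) and a finite {\em digit set} $\sD\subset\RR^d$.

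\paragraph{Tile Functional Equation.}
{\em The nonempty compact set $T=T(A,\sD)$ satisfies}
\begin{equation}\label{tile}
A(T)=T+\sD .
\end{equation}

\paragraph{Inflation Functional Equation.}
{\em The discrete set $X$ satisfies, with multiplicities counted,}
\begin{equation}\label{infl}
X=A(X)+\sD .
\end{equation}

By \cite[Theorem 2.4]{LW03}, some iterate of (\ref{infl}) has a Delone solution if and only if $|\sD|=|\det A|$ and $T$ has positive measure. In that case $T$ tiles $\RR^d$ by translation. That theorem leaves two questions. Which real data $(A,\sD)$ have this property? And can the hierarchy force $T$ to tile only non-periodically? The second is the self-affine case of the periodic tiling conjecture \cite{LW96b}. For general tiles the conjecture was disproved by Greenfeld and Tao \cite{GT24}, and a counterexample in dimension three has been announced \cite{OA}.

On the line, Kenyon \cite{Ke92}, \cite{Ke97} and Lagarias and Wang \cite{LW96b} showed that the digits must be integers up to an affine map, and all tilings are periodic. In higher dimensions most work assumes that $A$ and $\sD$ are integral. If $\sD$ is a complete residue system modulo $A$, then $T$ has a lattice tiling \cite{LW97}; see also \cite{CHR}. An and He \cite{AH} recently described all integral digit sets that give tiles. They obtained periodic multiple tilings in every dimension, and periodic tilings in the plane.

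Real data behave differently once $d\ge 2$. Rows of tiles can slide past each other by irrational amounts \cite{Ke92}, so that the digits lie in no lattice and the solutions of (\ref{infl}) lack finite local complexity. The known restrictions on expansion maps, due to Kenyon and Solomyak \cite{KS} and Kwapisz \cite{Kw}, assume finite local complexity. Lee and Solomyak \cite{LS} ask whether, without it, the eigenvalues must even be algebraic integers.

This paper answers both questions above for arbitrary real data. Its main point is that sliding along an invariant subspace is the only way in which rationality or periodicity can fail. The results are stated in \S2.

In \S3 we show that the digits at different levels of the hierarchy may be dilated independently of each other, and we deduce a first rationality statement. The underlying dilation lemma is Tijdeman's \cite{Ti}; measurable versions appear in \cite{GGRT}. In \S4 we introduce a stationary random tiling and the densities of its columns along an invariant subspace. The averaging over dilations used there follows \cite{Bh} and \cite{GT21}. In \S5 we study how the projections of these columns overlap. The graph involved is a relative of Solomyak's overlap graph \cite{So}, and the maximal cluster argument is modelled on one of Schief \cite{Sch}.

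In \S6 we prove that a tile which does not split along a subspace is integral and periodic. In \S7 we treat a general tile by induction on the dimension. The use of invariant cosets in a torus, and of an induction over fibers, goes back to \cite{CHR} and \cite{LW97}. In \S8 we determine the possible matrices and give the decision procedure, and \S9 contains examples. Systems with several tile types are not treated, since the dilation lemma does not apply to them.

\paragraph{Notation.}
The arguments pass to subspaces and quotients, so we work in a Euclidean space $E$ of finite dimension. We put $m=|\det A|$. A subspace $V$ is {\em invariant} if $AV=V$. Then $\pi_V:E\to E/V$ is the projection, $m_V=|\det(A|_V)|$, and $V^\perp$ is the annihilator of $V$ in the dual space $E^*$. Maps induced by $A$ are again written $A$, and $A^*$ is the transpose. A {\em lattice} is a discrete subgroup that spans the space, and a set or function is {\em periodic} if it is invariant under a lattice. We write $\ee(t)=e^{2\pi it}$, $\hat f(\zeta)=\int f(x)\ee(-\zeta\cdot x)\,dx$, and $\delta_F=\sum_{x\in F}\delta_x$.

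\section{Definitions and Main Results}

Let $\sD_n=\sD+A\sD+\dots+A^{n-1}\sD$. The solution of (\ref{tile}) is
$$T(A,\sD)=\Bigl\{\sum_{j\ge1}A^{-j}a_j:\ a_j\in\sD\Bigr\}=T(A^n,\sD_n).$$

\begin{defi}
We call $(A,\sD)$ a {\em tile pair} if $|\sD|=m$ and $T=T(A,\sD)$ has positive measure. Then $T$ is a {\em self-affine tile}. A discrete set $X$ is a {\em tiling set} for $T$ if $1_T*\delta_X=1$ almost everywhere.
\end{defi}

\begin{theorem}[Periodic Tiling Theorem]\label{thA}
Every self-affine tile in $\RR^d$ has a periodic tiling set.
\end{theorem}

This rests on a description of all tile pairs, which is simplest under the following normalization.

\begin{defi}
The matrix $A$ is {\em regular} if no quotient of two distinct eigenvalues is a root of unity.
\end{defi}

Every $A$ has a regular power $A^k$, and replacing $(A,\sD)$ by $(A^k,\sD_k)$ does not change $T$. Regularity is inherited by powers, restrictions and quotients. If $A$ is regular and $k\ge1$, then Hermite interpolation expresses $A$ as a polynomial in $A^k$. So a subspace invariant under a power of $A$ is invariant under $A$.

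\begin{theorem}[Digit Set Criterion]\label{thB}
Let $A$ be regular and expanding, and let $|\sD|=m$. Then $(A,\sD)$ is a tile pair if and only if there are invariant subspaces
$$0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_s=\RR^d$$
such that, for each $i$, the image $F_i$ of $(\sD-\sD)\cap V_i$ in $V_i/V_{i-1}$ has the following properties.
\begin{itemize}
\item[\rm (a)] The vectors $A^ju$, with $j\ge0$ and $u\in F_i$, generate a lattice in $V_i/V_{i-1}$.
\item[\rm (b)] If $\sum_{j=0}^{n}A^ju_j=0$ with all $u_j\in F_i$, then all $u_j=0$.
\end{itemize}
\end{theorem}

No condition is placed on the components of the digits that are discarded in forming the $F_i$. This is where irrational sliding enters.

\begin{defi}
An invariant subspace $V$ {\em splits} $\sD$ if $|\pi_V\sD|=m/m_V$. A tile pair is {\em indecomposable} if the only subspaces that split $\sD$ are $0$ and the whole space.
\end{defi}

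The two theorems above are derived from the next one.

\begin{theorem}[Rigidity Theorem]\label{thC}
Let $(A,\sD)$ be an indecomposable tile pair with $A$ regular. Then the sets $A^j(\sD-\sD)$, $j\ge0$, generate a lattice, so that $A$ and a translate of $\sD$ are integral in a suitable basis. If $0\in\sD$ and $0$ is interior to $T$, then the solution $X_0=\bigcup_n\sD_n$ of {\rm(\ref{infl})} is periodic.
\end{theorem}

The last two results do not assume regularity.

\begin{theorem}\label{thD}
A real expanding matrix belongs to some tile pair if and only if its characteristic polynomial has integer coefficients.
\end{theorem}

\begin{theorem}\label{thE}
There is an algorithm which, given an expanding matrix $A$ and a digit set $\sD$ with real algebraic entries, decides whether $(A,\sD)$ is a tile pair. Equivalently, it decides whether some iterate of {\rm(\ref{infl})} has a Delone solution.
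\end{theorem}

\section{Dilation of Digit Sets}

We use the following known result, which is \cite[Theorem 1.1]{LW96a} and is also the one-tile case of \cite[Theorem 5.5]{LW03}.

\begin{prop}\label{known}
Let $|\sD|=m$. The following are equivalent.
\begin{itemize}
\item[\rm (i)] $T$ has positive measure.
\item[\rm (ii)] $T$ is the closure of its interior, and $\partial T$ has measure zero.
\item[\rm (iii)] There is $\delta>0$ such that, for every $n$, different strings $(a_j)\in\sD^n$ have sums $\sum_{j<n}A^ja_j$ at distance at least $\delta$.
\end{itemize}
\end{prop}

From here through \S6, $(A,\sD)$ is a tile pair. The translates in $A^nT=T+\sD_n$ overlap only in null sets. So if $X$ is a tiling set, then $\sigma X:=AX+\sD$ is one also. If $0\in\sD$ and $0$ is interior to $T$, then $\bigcup_n\sD_n$ is a tiling set. We take $\delta$ so small that $T\cap(T+v)$ has positive measure whenever $|v|<\delta$.

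Let $\Delta$ be the increasing union of the sets $\sD_n-\sD_n$, and let $G$ be the group it generates. Then
\begin{equation}\label{Delta}
A^n\Delta+(\sD_n-\sD_n)\subseteq\Delta\qquad(n\ge1),
\end{equation}
and in particular $A\Delta\subseteq\Delta$.

\begin{lemma}\label{fiber}
Let $V$ be invariant. A coset of $V$ contains at most $Cm_V^n$ points of $\sD_n$, with $C$ independent of $n$, and it contains at most $m_V$ points of $\sD$. Hence $V$ splits $\sD$ if and only if every coset meeting $\sD$ contains exactly $m_V$ digits. In that case $(A,\pi_V\sD)$ is a tile pair in $E/V$, with tile $\pi_VT$.
\end{lemma}

\begin{proof}
The sets $A^{-n}\sD_n$ are uniformly bounded. So the points of $\sD_n$ in a coset, together with their $\delta$-neighborhoods in that coset, lie in a translate of $A^nK$ for a fixed bounded $K\subset V$. Comparing volumes gives the first bound. If a coset contains $N$ digits, then some coset contains $N^n$ points of $\sD_n$, so $N\le m_V$. The last assertion holds because $\pi_VT$ has positive measure.
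\end{proof}

We regard a finitely supported integer function on a vector space as an element of its group ring, and call the greatest common divisor of its values its {\em content}. The group is torsion-free and abelian, so Gauss's lemma holds: content is multiplicative under convolution.

\begin{lemma}\label{dil}
Let $X$ be a tiling set, let $n,J\ge1$, and let $r_0,\dots,r_{J-1}$ be integers prime to $m$. Then, almost everywhere,
\begin{equation}\label{dileq}
1_T*\delta_{r_0\sD_n}*\delta_{r_1A^n\sD_n}*\dots*\delta_{r_{J-1}A^{n(J-1)}\sD_n}*\delta_{A^{nJ}X}=1 .
\end{equation}
Consequently $\bigl|\sum_{j<J}r_jA^{nj}u_j\bigr|\ge\delta$ whenever the $u_j\in\sD_n-\sD_n$ are not all zero.
\end{lemma}

\begin{proof}
Let $F$ be a set of $N\ge2$ points, and let $g$ take nonnegative integer values and satisfy $\delta_F*g=1$. We claim that $h=\delta_{rF}*g$ equals $1$ for every $r$ prime to $N$. It is enough to treat $r=-1$ and $r$ prime.

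If $r$ is prime, then $h\equiv\delta_F^{*r}*g=N^{r-1}\equiv1\pmod r$, so $h\ge1$. If $r=-1$, note that $g$ is the indicator of a set whose translates by $F$ are essentially disjoint. The same is then true of its translates by $-F$, so $h\le1$. In both cases $h-1$ has constant sign and $\delta_F*(h-1)=0$. This proves the claim.

When all $r_j=1$, equation (\ref{dileq}) says that $\sigma^{nJ}X$ is a tiling set. The general case follows by applying the claim to one factor at a time. The last assertion follows from (\ref{dileq}) and the choice of $\delta$.
\end{proof}

\begin{lemma}\label{cyclic}
Let $\Lambda$ be a lattice in a space of dimension $h$, and let $B$ be an invertible linear map of that space. If $B^ju\in\QQ\Lambda$ for $h+1$ consecutive values of $j$, then $B^ju\in\QQ\Lambda$ for all $j\in\ZZ$.
\end{lemma}

\begin{proof}
These $h+1$ vectors are linearly dependent over $\QQ$. So their rational span is mapped into itself by $B$. Since it has finite dimension, it is mapped onto itself.
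\end{proof}

\begin{prop}\label{rat}
Let $A$ be regular, and let $V\neq0$ be an invariant subspace spanned by $\Delta\cap V$. Then there is an invariant subspace $V'\subsetneq V$ such that:
\begin{itemize}
\item[\rm (i)] the rational span $\sQ$ of the image of $\Delta\cap V$ in $V/V'$ satisfies $\dim_\QQ\sQ=\dim V/V'$;
\item[\rm (ii)] the characteristic polynomial of $A$ on $V/V'$ lies in $\ZZ[x]$.
\end{itemize}
\end{prop}

\begin{proof}
For a finite set $F\subset\Delta\cap V$ of nonzero vectors spanning $V$, let $V(F)$ be the identity component of the closure of the group $\langle F\rangle$. Choose $F$ so that $\dim V(F)$ is maximal. For any $g\in\Delta\cap V$, the group $\langle F,g\rangle$ is then discrete modulo $V(F)$. So a nonzero multiple of $g$ lies in $\langle F\rangle+V(F)$.

Choose $n$ with $F\subset\sD_n-\sD_n$, and put $B=A^n$. Let $(u_j)_{j\ge0}$ be a sequence in $F$, with some period $p$, in which each element of $F$ occurs $\dim V+1$ times in a row. Let $H$ be the closure of the group generated by the vectors $B^ju_j$. Then $H$ spans $V$, and $B^pH\subseteq H$.

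Suppose that $H=V$. Then the vectors $mB^ju_j$ with $j<J$ generate a group that comes within distance less than $\delta$ of every point of $V$, for $J$ large. So there are integers $s_j$ with
$$\Bigl|\sum_{j<J}(1+ms_j)B^ju_j\Bigr|<\delta .$$
This contradicts Lemma \ref{dil}.

Thus the identity component $V'$ of $H$ is a proper subspace of $V$. It is invariant under $B^p$, and therefore under $A$. The group $\Lambda=H/V'$ is a lattice in $V/V'$ with $B^p\Lambda\subseteq\Lambda$. By Lemma \ref{cyclic} the image of $F$ lies in $\QQ\Lambda$. So $\langle F\rangle$ is discrete modulo $V'$, and $V(F)\subseteq V'$. By the first paragraph, $\sQ=\QQ\Lambda$, which is (i).

Since $A\Delta\subseteq\Delta$, we have $A\sQ\subseteq\sQ$, so the characteristic polynomial is rational. Its roots are algebraic integers because $A^{np}\Lambda\subseteq\Lambda$. This gives (ii).
\end{proof}

\section{Column Weights}

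Let $(a_j)_{j\in\ZZ}$ be independent random digits, each uniformly distributed on $\sD$. Put
$$s_n=\sum_{j<n}A^ja_j,\qquad X=\bigcup_{n\ge1}(\sD_n-s_n).$$
The union is increasing. In \S4--\S6 the letter $X$ denotes this random set.

\begin{lemma}\label{random}
{\rm (i)} $X-X=\Delta$, and almost surely $X$ is a tiling set.

{\rm (ii)} $\sigma X$ and each translate $X+v$ have the same law as $X$.

{\rm (iii)} Every translation invariant measurable function of $X$ is almost surely constant.
\end{lemma}

\begin{proof}
The tiles $T+x$, $x\in\sD_n-s_n$, fill $A^nT-s_n$, and $A^{-n}s_n$ is uniformly distributed on $T$. Since $\partial T$ is null, a fixed ball lies in $A^nT-s_n$ with probability tending to one. This gives (i). It also shows that $X$ agrees with $\sD_n-s_n$ on a fixed ball with probability tending to one. The laws of $s_n$ and $s_n-v$ differ by $o(1)$ in total variation, so $X+v$ has the law of $X$. Passing from $X$ to $\sigma X$ shifts the sequence $(a_j)$, which completes (ii). Changing the digits $a_j$ with $j<n$ only translates $X$, so (iii) follows from Kolmogorov's zero-one law.
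\end{proof}

Put $N(f)=\sum_{x\in X}f(x)$. Since $X$ is stationary and $\delta$-separated, it has a spectral measure. This is the translation bounded positive measure $\rho$ on $E^*$ with
$$\EE|N(f)|^2=\int|\hat f|^2\,d\rho\qquad(f\in C_c^\infty(E)).$$
For invariant $V$, let $\rho_V$ be the restriction of $\rho$ to $V^\perp$.

\begin{lemma}\label{spec}
{\rm (i)} $A^*(\supp\rho_V)\subseteq\supp\rho_V$.

{\rm (ii)} For each $R$ there is $k$ with the following property. If $\zeta\in\supp\rho$ and $0<|\zeta|\le R$, then $\zeta\cdot u\in\frac1m\ZZ\setminus\ZZ$ for some $u\in A^{-k}(\sD_k-\sD_k)$.
\end{lemma}

\begin{proof}
(i) Let $M(\zeta)=\frac1m\sum_{a\in\sD}\ee(\zeta\cdot a)$. The sum of $f$ over $\sigma X$ is $N(f_1)$, where $f_1(x)=\sum_af(Ax+a)$, and $\hat f_1(A^*\zeta)=M(\zeta)\hat f(\zeta)$. By Lemma \ref{random}(ii), $\rho$ is therefore $|M|^2$ times its own image under $(A^*)^{-1}$. This identity restricts to $V^\perp$, and (i) follows.

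(ii) Fix $\psi\in C_c^\infty(E)$ with integral one. Choose $k$ so large that $\hat\psi\,\hat 1_T$ has no zero of the form $(A^*)^{-k}\zeta$ with $|\zeta|\le R$. For $r\equiv1\pmod m$ let
$$f(x)=(\psi*1_T*\delta_{r\sD_k})(-A^kx).$$
By Lemma \ref{dil}, the sum of $f$ over any tiling set is $1$. So $N(f-f(\cdot-v))=0$ for every $v$, and hence $\hat f$ vanishes on $\supp\rho\setminus\{0\}$. For $\zeta$ as in the statement, $\theta=(A^*)^{-k}\zeta$ and a fixed $a'\in\sD_k$, this says that
$$\sum_{a\in\sD_k}\ee(r\theta\cdot(a-a'))=0\qquad\mbox{for all }r\equiv1\ (\mathrm{mod}\ m).$$
Average over these $r$. We find that the numbers $\ee(\theta\cdot(a-a'))$ with $m\theta\cdot(a-a')\in\ZZ$ have sum zero. The term $a=a'$ equals $1$, so some other term differs from $1$. Take $u=A^{-k}(a-a')$ for that term.
\end{proof}

\begin{defi}
An invariant subspace $V$ is {\em admissible} if $\pi_VG$ is a lattice in $E/V$. The whole space $E$ is admissible.
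\end{defi}

Let $V$ be admissible, and write $\pi=\pi_V$. Then $\pi X$ lies in one coset of the lattice $\pi G$, so $X$ is a union of {\em columns} $X\cap\pi^{-1}(y)$. Let $Q_R$ be the ball of radius $R$ in $V$. For $\xi\in E^*$ and $y\in E/V$, choose $\tilde y\in\pi^{-1}(y)$ and define the {\em column weight}
\begin{equation}\label{weight}
w_X^\xi(y)=\lim_{R\to\infty}\frac1{\vol Q_R}\sum_{x\in X\cap(\tilde y+Q_R)}\ee(\xi\cdot x).
\end{equation}
The choice of $\tilde y$ does not matter. We write $w_X=w_X^0$. For $V=0$ this is the indicator of $X$.

\begin{lemma}\label{col}
For each $\xi$, almost surely the limit {\rm(\ref{weight})} exists for all $y$. The function $w_X$ is bounded, and it is positive exactly on $\pi X$. Moreover, almost surely,
\begin{equation}\label{subdiv}
w^\xi_{\sigma^nX}(y)=m_V^{-n}\sum_{a\in\sD_n}\ee(\xi\cdot a)\,w_X^{(A^*)^n\xi}\bigl(A^{-n}(y-\pi a)\bigr),
\end{equation}
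and for $g\in C_c^\infty(E/V)$,
\begin{equation}\label{planch}
\EE\Bigl|\sum_yw_X^\xi(y)g(y)\Bigr|^2=\int_{\eta\in V^\perp}|\hat g(\eta)|^2\,d\rho(\xi+\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take $f_0\in C_c^\infty(E)$ whose integral over $\pi^{-1}(y)$ is $g(y)$, and let $f(x)=\ee(\xi\cdot x)f_0(x)$. By the ergodic theorem for the action of $V$, the averages
$$\frac1{\vol Q_R}\int_{Q_R}\ee(\xi\cdot v)\,N(f(\cdot-v))\,dv$$
converge almost surely and in $L^2$. Up to an error $O(1/R)$, such an average is the sum over $y$ of $g(y)$ times the $R$-th quotient in (\ref{weight}).

Let $f_0$ run through countably many nonnegative functions whose positivity sets cover $E$, each with support so small that it meets at most one column. This shows that the limits (\ref{weight}) exist. The ergodic average of a nonnegative function is almost surely positive where the function is positive. So $w_X>0$ on $\pi X$. Boundedness holds because $X$ is $\delta$-separated.

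The corresponding averages of $\ee(\xi\cdot v)f(\cdot-v)$ have Fourier transforms that converge in $L^2(\rho)$ to $\hat f\,1_{\xi+V^\perp}$. Since $\hat f(\xi+\eta)=\hat g(\eta)$ for $\eta\in V^\perp$, we get (\ref{planch}).

The ergodic limit is unchanged when $Q_R$ is replaced by the ellipsoid $A^{-n}Q_R$. Each column of $\sigma^nX$ is a disjoint union of images of columns of $X$ under maps $x\mapsto A^nx+a$, $a\in\sD_n$. This gives (\ref{subdiv}).
\end{proof}

Apply (\ref{planch}) to $g-g(\cdot-\lambda)$. It shows, for any lattice $\Lambda_0\subset E/V$ with dual lattice $\Lambda_0^*\subset V^\perp$, that
\begin{equation}\label{perspec}
w_X^\xi\mbox{ is almost surely $\Lambda_0$-invariant}\iff \rho|_{\xi+V^\perp}\mbox{ is carried by }\xi+\Lambda_0^* .
\end{equation}
Also, $\ee(\gamma\cdot y)$ is constant on $\pi X$ when $\gamma\in(\pi G)^*$. So (\ref{planch}) shows that $\rho_V$ is invariant under translation by $(\pi G)^*$.

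We say that $V$ has {\em periodic weights} if $w_X$ is almost surely invariant under a fixed subgroup of finite index in $\pi G$.

\section{Overlap Graphs}

In this section $(A,\sD)$ is indecomposable, and $V\neq0$ is admissible and has periodic weights, with period lattice $\Lambda_0$. We write $\pi=\pi_V$ and $\bar T=\pi T$. The set $\bar T$ is the closure of its interior, and $A^n\bar T=\bar T+\pi\sD_n$.

By Lemma \ref{random}, the translation class of $w_X$ is almost surely constant, and each $w_{\sigma^nX}$ is a translate of $w_X$. Fix an $X$ for which this and Lemma \ref{col} hold. Then $Y=\pi X$ is $\Lambda_0$-invariant, $\bar T+Y=E/V$, and
$$Y_n:=\pi(\sigma^nX)=A^nY+\pi\sD_n$$
is a translate of $Y$.

Two points $y,y'\in E/V$ {\em overlap} if the interiors of $\bar T+y$ and $\bar T+y'$ meet. This makes $Y$, and each $Y_n$, into a graph. The points of $A^ny+\pi\sD_n$ are the {\em descendants} of $y$ at level $n$. Two points are {\em linked} if they have a common descendant at some level, and hence at all later levels. Both relations depend only on $y-y'$. If descendants of $y$ and $y'$ at the same level overlap, or are linked, then the same is true of $y$ and $y'$.

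\begin{lemma}\label{link}
Overlapping points of $Y$ are linked.
\end{lemma}

\begin{proof}
Call $F\subset E/V$ a {\em cluster} if it lies in a translate of some $\pi\sD_N$, no two of its points are linked, and the interiors of the sets $\bar T+y$, $y\in F$, have nonempty intersection $O(F)$. A cluster has bounded diameter and lies in a coset of $\pi G$. So there is a cluster $F$ of maximal size $k$. It suffices to show that $k=1$.

Fix $y_1\in F$. For large $n$, some descendant $z$ of $y_1$ at level $n$ satisfies $\bar T+z\subset A^nO(F)$. The descendants of $z$ at level $N$ include a translate $F'$ of $F$, and $O(F')\subset A^{n+N}O(F)$. For each other $y\in F$, the set $O(F')$ is therefore covered by finitely many sets $\bar T+z'$, where $z'$ descends from $y$ at level $n+N$.

The boundaries of these sets are nowhere dense. So we can choose one such $z'$ for each $y\neq y_1$ in such a way that the interiors of the chosen sets and $O(F')$ have a common point. Adjoining these $k-1$ points to $F'$ gives a set of pairwise unlinked points inside a translate of $\pi\sD_{n+2N}$. This is a cluster of size $2k-1$. Hence $k=1$.
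\end{proof}

\begin{lemma}\label{conn}
The graph $Y$ is connected.
\end{lemma}

\begin{proof}
For a component $C$, let $O_C$ be the union of the interiors of the sets $\bar T+y$, $y\in C$. These open sets are pairwise disjoint, and the closure of $O_C$ is $S_C=\bar T+C$. The group $\Lambda_0$ permutes the components with finitely many orbits. Let $U_C$ be the linear span of the stabilizer of $C$. The component $C$ is a finite union of orbits of its stabilizer, so $S_C$ lies within bounded distance of $U_C$.

The descendants of $C$ at level $n$ form a union of components of $Y_n$, and $A^nS_C$ is the union of the corresponding sets $S_{C'}$. For large $n$ the set $A^nO_C$ contains a large ball, so every component of $Y$ has a translate among these $C'$. Hence $U_{C'}\subseteq A^nU_C$ for all $C,C'$ and all large $n$. It follows that all the $U_C$ equal one invariant subspace $U$.

Let $\Lambda_1$ be the intersection of the stabilizers. It is a lattice in $U$. Each $A^nS_C$ is $\Lambda_1$-invariant, so the closed set $S_C$ is invariant under $A^{-n}\Lambda_1$ for all $n$, and therefore under $U$. If $U=E/V$, then $S_C=E/V$ and there is only one component.

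Suppose that $U\neq E/V$, and let $\tilde U=\pi^{-1}U$. Then $0\neq\tilde U\neq E$. We show that $\tilde U$ splits $\sD$, which is a contradiction.

For a union $C$ of components, record the mass per unit volume of the weights on $C$ in each coset of $U$. This gives a function on $E/\tilde U$. Let $q$ be this function for one component $C$ of $Y$, and let $q_n$ be the function for its descendants at level $n$, formed with $w_{\sigma^nX}$. The function $q$ is nonzero and finitely supported. The weights are $\Lambda_1$-invariant and take values in a finite set independent of $n$. So all values of $q$ and of the $q_n$ lie in one finitely generated subgroup of $\RR$.

Let $P$ be the image of $\delta_\sD$ in $E/\tilde U$, and write $A_*$ for the image of a measure under $A$. Points outside $C$ have no descendant in common with $C$, so (\ref{subdiv}) gives
$$m_{\tilde U}^{\,n}\,q_n=P*A_*P*\dots*A_*^{n-1}P*A_*^nq .$$
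The number $m_{\tilde U}$ is rational, because $A$ preserves the lattice $\pi_{\tilde U}G$ and $m$ is an integer. Apply to all values a $\QQ$-linear map $\RR\to\QQ$ that is integral on the subgroup above and does not annihilate $q$. Let $c$ be the content of $P$. By Gauss's lemma, a fixed positive integer times $(c/m_{\tilde U})^n$ is an integer for every $n$. So $c\ge m_{\tilde U}$. Thus every coset of $\tilde U$ meeting $\sD$ contains at least $m_{\tilde U}$ digits, and $\tilde U$ splits $\sD$ by Lemma \ref{fiber}.
\end{proof}

\begin{prop}\label{cocycle}
Let $\chi$ be a homomorphism from $G$ to an abelian group $K$ that vanishes on $\Delta\cap V$. Suppose that $\chi\circ A^k=\theta\circ\chi$ for some $k\ge1$ and some injective endomorphism $\theta$ of $K$. Fix $x_0\in X$. Then $\kappa(\pi x)=\chi(x-x_0)$ defines a function $\kappa:Y\to K$, and there is a homomorphism $L:\Lambda_0\to K$ with
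$$\kappa(y+\lambda)-\kappa(y)=L(\lambda)\qquad(y\in Y,\ \lambda\in\Lambda_0).$$
\end{prop}

\begin{proof}
Two points of a column differ by an element of $\Delta\cap V$, so $\kappa$ is well defined. Let $x,x'\in X$ have overlapping projections $y,y'$. By Lemma \ref{link} there are a multiple $n$ of $k$ and $a,a'\in\sD_n$ with $A^n(y-y')=\pi(a'-a)$. We may choose $n,a,a'$ to depend only on $y-y'$. By (\ref{Delta}), the vector $A^n(x-x')+a-a'$ lies in $\Delta\cap V$. Hence
$$\theta^{n/k}\bigl(\kappa(y)-\kappa(y')\bigr)=\chi(a'-a).$$
So $\kappa(y)-\kappa(y')$ depends only on $y-y'$ when $y$ and $y'$ overlap. Therefore $\kappa(y+\lambda)-\kappa(y)$ takes the same value at both ends of each edge of $Y$. It is constant by Lemma \ref{conn}, and this constant is additive in $\lambda$.
\end{proof}

\section{Rigidity of Indecomposable Tiles}

In this section $(A,\sD)$ is indecomposable and $A$ is regular.

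\begin{prop}\label{per}
Every admissible subspace has periodic weights.
\end{prop}

\begin{proof}
We use induction on the codimension of $V$. The case $V=E$ is trivial. Let $V\neq E$, let $\Gamma=(\pi_VG)^*$, and let $\Sigma$ be the image of $\supp\rho_V$ in the torus $V^\perp/\Gamma$. A {\em rational coset} is the image in this torus of a set $\xi+W$, where $\xi\in\QQ\Gamma$ and the subspace $W$ is spanned by vectors of $\Gamma$.

Apply Lemma \ref{spec}(ii) to a ball containing a fundamental domain of $\Gamma$. For $\zeta\in V^\perp$, the condition found there forces $\pi_Vu$ to be a nonzero vector of $\QQ\,\pi_VG$. So $\Sigma$ lies in a finite union of proper rational cosets.

An intersection of rational cosets is a finite union of rational cosets, and such unions satisfy the descending chain condition. So there is a smallest such union $Z$ containing $\Sigma$. By Lemma \ref{spec}(i) and minimality, $A^*Z\subseteq Z$. If $Z$ is finite, then (\ref{perspec}) shows that $V$ has periodic weights. We assume that $Z$ has positive dimension and derive a contradiction.

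\medskip\noindent{\em Step 1. An invariant coset.}
The map $A^*$ sends the components of $Z$ of top dimension to components of top dimension. So one of them, say $C$, is fixed by a power $(A^*)^k$. Write $C$ as the image of $\xi+W$. Since $(A^*)^k-I$ is invertible on $W$, we can choose the rational point $\xi$ so that
\begin{equation}\label{fixed}
(A^*)^k\xi-\xi\in\Gamma .
\end{equation}
We have $W=U^\perp$ for a subspace $U$ with $V\subsetneq U\subsetneq E$. It is invariant by regularity, and it is admissible because $W$ is rational. By induction, $U$ has periodic weights.

By minimality of $Z$, some point of $\Sigma\cap C$ lies on no other component. Hence $\rho(\xi+U^\perp)>0$. From now on weights are taken along $U$. By (\ref{planch}), the expected sum $I$ of $|w_X^\xi|$ per unit volume of $E/U$ is positive. It is finite because $|w^\xi_X|\le w_X$.

\medskip\noindent{\em Step 2. The phase is constant on columns.}
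Let $n$ be a multiple of $k$. By (\ref{fixed}), the function $\ee(((A^*)^n\xi-\xi)\cdot x)$ is constant on $X$. So $w_X^{(A^*)^n\xi}$ is $w_X^\xi$ times a constant of modulus one. Take absolute values in (\ref{subdiv}), after collecting the digits with the same projection, and use the fact that $\sigma^nX$ has the law of $X$. This gives
$$I\le I\cdot m^{-n}\sum_{y\in E/U}\ \Bigl|\sum_{a\in\sD_n,\ \pi_Ua=y}\ee(\xi\cdot a)\Bigr| .$$
There are $m^n$ terms in all, so no inner sum has any cancellation. Thus the character $\chi(g)=\ee(\xi\cdot g)$ of $G$ is trivial on $\Delta\cap U$.

\medskip\noindent{\em Step 3. The phase is periodic.}
By (\ref{fixed}), $\chi\circ A^k=\chi$. So Proposition \ref{cocycle} applies to $U$ and $\chi$. The values of $\chi$ are $N$-th roots of unity, where $N\xi\in\Gamma$. Hence $\kappa$ is invariant under $N\Lambda_0$, where $\Lambda_0$ is the period lattice of the weights along $U$. The function $w_X^\xi$ is a constant multiple of $\kappa\,w_X$, so it too is invariant under $N\Lambda_0$.

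By (\ref{perspec}), the restriction of $\rho$ to $\xi+U^\perp$ is carried by a discrete set whose image in the torus is a finite set of rational points. Every point of $\Sigma\cap C$ that lies on no other component belongs to this finite set. So $C$ can be replaced in $Z$ by finitely many points, contrary to minimality.
\end{proof}

\begin{prop}\label{descend}
Every admissible subspace $V\neq0$ contains a strictly smaller admissible subspace.
\end{prop}

\begin{proof}
The columns of $X$ have positive density by Lemma \ref{col}, so $\Delta\cap V$ spans $V$. Take $V'$ and $\sQ$ from Proposition \ref{rat}. Let $K$ be the rational vector space $(E/V')/\sQ$, and let $\chi:G\to K$ be the natural map. The maps $A$ and $A^n-I$, $n\ge1$, are bijective on $E/V'$ and on $\sQ$. Hence they are bijective on $K$.

Write $\pi=\pi_V$. By Proposition \ref{per} we may apply Proposition \ref{cocycle}, with $k=1$ and $\theta=A$. Extend the resulting map $L$ to a $\QQ$-linear map on $\QQ\,\pi G$, and put $\phi=\chi-L\pi$. The function $x\mapsto\phi(x-x_0)$ on $X$ depends only on $\pi x$ modulo $\Lambda_0$. So $\phi$ takes finitely many values on $X-X=\Delta$.

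Since $A\Delta\subseteq\Delta$, the map $\phi A-A\phi=(AL-LA)\pi$ also takes finitely many values on $\Delta$. But $\pi\Delta\supseteq\Lambda_0$ and $K$ is torsion-free, so $AL=LA$. Therefore $A$ permutes the finite set $\phi(\Delta)$. Its only periodic point in $K$ is $0$, so $\chi=L\pi$ on $G$.

It follows that the rational span of $\pi_{V'}G$ has dimension at most
$$\dim E/V+\dim_\QQ\sQ=\dim E/V'.$$
The characteristic polynomial of $A$ on $E/V'$ is the product of those on $E/V$ and on $V/V'$, so it lies in $\ZZ[x]$. Hence the group $\pi_{V'}G$, which is generated by the images of the sets $A^j(\sD-\sD)$, is finitely generated. It spans $E/V'$ and its rank is at most $\dim E/V'$. So it is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Start from $V=E$ and apply Proposition \ref{descend} repeatedly. We find that $0$ is admissible, that is, $G$ is a lattice. By Proposition \ref{per}, almost surely $X$ is invariant under a lattice $\Lambda_0$.

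Now let $0\in\sD$ be interior to $T$, and let $x\in X_0$ and $\lambda\in\Lambda_0$. Choose $n$ with $x\in\sD_n$ and $T+x+\lambda\subset A^nT$. Then $x+\lambda-s_n\in X$, and its tile lies in $A^nT-s_n$. That region is already filled by the tiles of $\sD_n-s_n$. Hence $x+\lambda\in\sD_n\subset X_0$.
\end{proof}

\section{Periodic Tilings and Digit Sets}

\begin{proof}[Proof of sufficiency in Theorem \ref{thB}]
Take two different strings of digits of the same length, and let $u_j$ be the differences of their entries. Let $i$ be the least index such that all $u_j$ lie in $V_i$. By (a) and (b), the image of $\sum_jA^ju_j$ in $V_i/V_{i-1}$ is a nonzero element of a fixed discrete group. So condition (iii) of Proposition \ref{known} holds.
\end{proof}

This argument does not use regularity, and in (a) it uses only discreteness.

\begin{proof}[Proof of Theorem \ref{thA} and of necessity in Theorem \ref{thB}]
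We may assume that $A$ is regular. We use induction on $\dim E$, the case of dimension zero being trivial. Let $V$ be a nonzero subspace of least dimension that splits $\sD$; possibly $V=E$. Write $\pi=\pi_V$. By Lemma \ref{fiber}, $(A,\pi\sD)$ is a tile pair, and the induction hypothesis applies to it.

\medskip\noindent{\em Step 1. Choice of origin.}
Choose digits $a_0,\dots,a_{k-1}$, with sum $a^*=\sum_jA^ja_j$, so that:
\begin{itemize}
\item[(1)] $A^{-k}(T+a^*)$ lies in the interior of $T$;
\item[(2)] every element of $\pi\sD$ occurs $\dim V+1$ times in a row in $(\pi a_j)$.
\end{itemize}
This is possible, since (1) is ensured by a suitable final block of digits and the earlier digits are then free. Put $\sD^*=\sD_k-a^*$. The tile $T^*=T(A^k,\sD^*)$ is the translate of $T$ that moves the fixed point of $x\mapsto A^{-k}(x+a^*)$ to the origin. So $0\in\sD^*$ is interior to $T^*$.

The iterated digit sets of $(A^k,\sD^*)$ increase to a tiling set $X^*$ for $T^*$. For the same reason, $\pi X^*$ is a tiling set for $\pi T^*$.

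\medskip\noindent{\em Step 2. The fiber is indecomposable.}
Let $B_j=(\sD-a_j)\cap V$, which has $m_V$ elements. Different strings in $\pi\sD$ have different sums, so
$$B^*:=\sD^*\cap V=B_0+AB_1+\dots+A^{k-1}B_{k-1}.$$
This set has $m_V^k$ elements. By Proposition \ref{known}(iii), $(A^k,B^*)$ is a tile pair in $V$.

Suppose that a subspace $U$ with $0\ne U\subsetneq V$ splits $B^*$. By regularity, $U$ is invariant under $A$. Let $P_j$ be the image of $\delta_{B_j}$ in $V/U$. By Lemma \ref{fiber}, the values of $P_j$ are at most $m_U$, while all nonzero values of $P_0*A_*P_1*\dots*A_*^{k-1}P_{k-1}$ equal $m_U^k$. By Gauss's lemma each $P_j$ has content $m_U$. By (2), every coset of $U$ meeting $\sD$ then contains exactly $m_U$ digits. So $U$ splits $\sD$, contrary to the choice of $V$.

Thus Theorem \ref{thC} applies to $(A^k,B^*)$. In particular the sets $A^{kj}(B^*-B^*)$ generate a lattice $\Lambda$ in $V$.

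\medskip\noindent{\em Step 3. The flag.}
Let $V_1=V$, and let $V_2,\dots,V_s$ be the preimages of the nonzero members of a flag for $(A,\pi\sD)$. Conditions (a) and (b) hold for $i\ge2$ by induction. Condition (b) holds for $i=1$ because different strings in $\sD$ have different sums.

Let $u\in F_1=(\sD-\sD)\cap V$. By (2), $u\in B_j-B_j$, and so $A^ju\in\Lambda$, for $\dim V+1$ consecutive values of $j$. By Lemma \ref{cyclic}, all $A^ju$ lie in $\QQ\Lambda$. Since $A^k\Lambda\subseteq\Lambda$, the map $A|_V$ satisfies a monic integer polynomial. So the vectors $A^ju$, $j\ge 0$, $u\in F_1$, generate a finitely generated subgroup of $\QQ\Lambda$. It contains $\Lambda$, so it is a lattice. This is (a) for $i=1$.

\medskip\noindent{\em Step 4. The tiling.}
The origin is interior to $\pi T^*$, so it lies in no other translate $\pi T^*+\pi a$ with $a\in\sD^*$. It follows, one digit at a time, that an expansion of a point of $T^*\cap V$ uses only digits of $B^*$. Hence $T(A^k,B^*)=T^*\cap V$, and this set has $0$ in its interior relative to $V$.

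The set $X_1=X^*\cap V$ is the union of the iterated digit sets of $(A^k,B^*)$, again because sums in $\pi\sD$ are distinct. By Theorem \ref{thC}, $X_1$ is invariant under a lattice in $V$.

A tile $T^*+x$ with $x\in X^*\setminus V$ has projection disjoint from the interior of $\pi T^*$. Therefore the translates of $T^*$ by $X_1$ alone tile the cylinder $\pi^{-1}(\pi T^*)$. By induction, $\pi T^*$ has a periodic tiling set $X_2\subset E/V$. Let $\iota:E/V\to E$ be a linear section of $\pi$. Then $X_1+\iota(X_2)$ is a periodic tiling set for $T^*$, and hence for $T$.
\end{proof}

\section{Inflation Matrices and Decidability}

\begin{proof}[Proof of Theorem \ref{thD}]
Suppose that the characteristic polynomial lies in $\ZZ[x]$. For an irreducible factor, choose one eigenvector for each root, compatibly with complex conjugation. These vectors give a real invariant subspace on which $A$ is similar to the companion matrix of that factor. Repeating this in the quotient, we obtain a flag $(V_i)$ and lattices $\Lambda_i\subset V_i/V_{i-1}$ with $A\Lambda_i\subseteq\Lambda_i$.

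Let $R_i$ be a complete residue system for $\Lambda_i/A\Lambda_i$. Lift each $R_i$ to $V_i$, and let $\sD$ be the sum of the lifts. Then $|\sD|=m$ and $F_i=R_i-R_i\subset\Lambda_i$. Condition (b) holds because no nonzero element of $R_i-R_i$ lies in $A\Lambda_i$. By the sufficiency argument of \S7, $(A,\sD)$ is a tile pair.

Conversely, let $(A,\sD)$ be a tile pair. Put $U_0=E$, and let $U_{i+1}$ be the identity component of the closure of the group generated by $\Delta\cap U_i$. These subspaces are invariant, since $A\Delta\subseteq\Delta$. We show by induction that, if $U_i\neq0$, then $U_{i+1}\neq U_i$ and $\Delta\cap U_i$ generates a lattice in $U_i/U_{i+1}$. These lattices are mapped into themselves by $A$, so the theorem will follow.

First, $\Delta\cap U_i$ spans $U_i$. For $j<i$, the points of $\sD_n$ in a coset of $U_j$ occupy $O((m_{U_j}/m_{U_{j+1}})^n)$ cosets of $U_{j+1}$, by the induction hypothesis and the volume comparison in Lemma \ref{fiber}. So some coset of $U_i$ contains at least $c\,m_{U_i}^n$ points of $\sD_n$, with $c>0$ fixed. These points lie in one coset of the invariant subspace spanned by $\Delta\cap U_i$. By Lemma \ref{fiber}, that subspace is all of $U_i$.

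It remains to show that $\Delta\cap U_i$ does not generate a dense subgroup of $U_i$. Let $A^k$ be regular, let $(V_l)$ be a flag for $(A^k,\sD_k)$ as in Theorem \ref{thB}, and take the least $l$ with $U_i\subseteq V_l$. An element of $\Delta\cap V_l$ has the form $\sum_jA^{kj}u_j$ with $u_j\in\sD_k-\sD_k$, and condition (b) forces all $u_j$ into $V_l$. By (a), the group generated by $\Delta\cap U_i$ has discrete image in $V_l/V_{l-1}$. The image of $U_i$ there is a nonzero subspace, so this group is not dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thE}]
Compute $k$ such that $A^k$ is regular. If $|\sD|\neq m$ or $|\sD_k|\neq m^k$, the answer is no. Otherwise replace $(A,\sD)$ by $(A^k,\sD_k)$ and test the criterion of Theorem \ref{thB}.

By (a), each $V_i$ is the smallest invariant subspace containing some subset of $\sD-\sD$. So there are finitely many flags to try. Condition (a) holds if and only if the characteristic polynomial of $A$ on $V_i/V_{i-1}$ lies in $\ZZ[x]$, and the vectors $A^ju$ with $0\le j<d$ and $u\in F_i$ have real span and rational span both of dimension $\dim V_i/V_{i-1}$. This is linear algebra over a number field.

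Assume (a), and suppose that $\sum_{j=0}^nA^ju_j=0$. The partial sums
$$h_l=\sum_{j\ge l}A^{j-l}u_j=-\sum_{j<l}A^{j-l}u_j$$
are lattice points in a ball of computable radius, and $h_l=Ah_{l+1}+u_l$. Form the finite graph on the lattice points of this ball, with an edge $h\to Ah+u$ labelled $u$ for each $u\in F_i$. Condition (b) fails exactly when there is a path from $0$ to $0$ that uses a nonzero label, and this can be checked.
\end{proof}

\section{Examples}

\begin{exam}[Irrational digits on the line]
Let $A=3$ and $\sD=\{0,1,\alpha\}$ with $\alpha$ irrational. The only flag is $0\subset\RR$, and (a) fails. So $T$ has measure zero, as was known from \cite{Ke97} and \cite{LW96b}; compare \cite[Example 8.2]{LW03}.
\end{exam}

\begin{exam}[A tile pair that is not integral in any basis]
This example is of the type found by Kenyon \cite{Ke92}. Let $A=3I$ on $\RR^2$ and
$$\sD=\{(i+\alpha_j,\,j):\ i,j\in\{0,1,2\}\},$$
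where $\alpha_0=\alpha_1=0$ and $\alpha_2$ is irrational. Take $V_1$ to be the horizontal axis. Then $F_1$ and $F_2$ are both $\{0,\pm1,\pm2\}$, so this is a tile pair. The group $G$ has rank three. Thus indecomposability cannot be omitted from Theorem \ref{thC}. Almost every horizontal section of $T$ at height between $0$ and $1$ is a unit interval, and $\ZZ^2$ is a tiling set.
\end{exam}

\begin{exam}[An indecomposable pair with many invariant subspaces]
Let $A=2I$ and $\sD=\{(0,0),(1,0),(0,1),(-1,-1)\}$. The digits form a complete residue system modulo $2$, so this is a tile pair. Every line is invariant. A line splits $\sD$ only if the digits form two pairs parallel to it, and none of the three pairings has this form. So indecomposability is a condition on the digits as well as on the matrix.
\end{exam}

\begin{exam}[A periodic tile with no lattice tiling]
For $A=4$ and $\sD=\{0,1,8,9\}$ we have $T=[0,1]\cup[2,3]$. The set $\{0,1\}+4\ZZ$ is a tiling set. A lattice tiling set would have to be $2\ZZ$, which does not tile. So Theorem \ref{thA} cannot be strengthened to give lattice tilings.
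\end{exam}

\begin{exam}[Matrices that do and do not occur]
Let $A$ be the direct sum of a $2\times2$ Jordan block with eigenvalue $3+\sqrt2$ and the scalar matrix $(3-\sqrt2)I_2$. Its characteristic polynomial is $(x^2-6x+7)^2$, so it belongs to a tile pair with $49$ digits. It is not similar to a rational matrix, because its two conjugate eigenvalues have eigenspaces of different dimensions.

On the other hand, the matrices $\sqrt3\,I_2$ and ${\rm diag}(\pi,4/\pi)$ are expanding and have integer determinant. So they satisfy the Perron eigenvalue condition of \cite{LW03} with $3$ and $4$ digits respectively. By Theorem \ref{thD}, neither belongs to a tile pair.
\end{exam}

With several tile types the matrices are more varied, as the Fibonacci substitution shows, and we do not know the answer to the following question.

\medskip\noindent{\em Problem.} Given algebraic data $(A,\sD_{ij})$ with primitive subdivision matrix, can one decide whether some iterate of the inflation functional equation of \cite{LW03} has a Delone solution?

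\end{document}
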